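\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{mdframed}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\home}{\operatorname{home}}
\newcommand{\Est}{\mathtt{Est}}

\title{Vertex Fault-Tolerant Exact Distance Oracles:\\
Almost Quadratic Size with Constant Query Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study \emph{exact distance oracles} for graphs whose vertices may fail.
Given two vertices $s,t$ and a set $F$ of at most $f$ failed vertices, such an oracle reports the distance from $s$ to $t$ in $G-F$.

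Near-quadratic size and fast queries are known to be compatible for one or two failed vertices, and for any constant number of failed \emph{edges} in undirected graphs.
For $f\ge 3$ failed vertices, the known oracles need either about $n^f$ space or polynomial time per query.

We settle the exponent of the size for undirected $n$-vertex graphs with polynomially bounded integer weights.
For every constant $f$, we prove the following:
\begin{itemize}
\item For every constant $\epsilon>0$, there is a deterministic exact oracle with size $O(n^{2+\epsilon})$ and query time $O(1)$. Quadratic size is necessary even without faults.
\item The size can be reduced to $n^{2+o(1)}$, with query time $(\log n)^{o(1)}$.
\item The first result also holds for any mixture of $f$ failed vertices and edges.
\end{itemize}
We build on an idea of Parter and Petruschka: sort the faults into a few distance levels, and let all the faults in one kernel of a neighborhood cover share their precomputed information.
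Our main new tool is a neighborhood cover whose kernels cannot be shattered by vertex faults.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G=(V,E)$ be an undirected weighted graph on $n$ vertices.
Its distance matrix takes $n^2$ words and answers any distance query in constant time.
Once a few vertices of the network crash, however, any number of its entries may become wrong.
Storing a separate matrix for each set of $f$ crashed vertices takes about $n^{f+2}$ words, and running Dijkstra's algorithm after every crash is slow.
The following standard notion asks for a data structure that avoids both costs.

\begin{definition}
An \emph{exact $f$-vertex fault-tolerant ($f$-VFT) distance oracle} for $G$ is a data structure that, given $F\subseteq V$ with $|F|\le f$ and $s,t\in V-F$, returns $\dist_{G-F}(s,t)$.
\end{definition}

For $f=1$, Demetrescu, Thorup, Chowdhury and Ramachandran~\cite{DTCR08} obtained size $O(n^2\log n)$ and constant query time.
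For $f=2$, Duan and Pettie~\cite{DP09} obtained size $O(n^2\log^3 n)$ and query time $O(\log n)$.
Both oracles also work in directed graphs.
Duan and Pettie raised the question of handling any fixed number of faults, and expected that it would take a different approach.

For \emph{edge} faults in undirected graphs, such an approach was found by Duan and Ren~\cite{DR22}.
Their oracle has size $O(n^4)$ and query time $O(1)$ for every constant $f$.
Dey and Gupta~\cite{DG24} then reduced the size to $\tilde O(n^2)$, with polylogarithmic query time.\footnote{Throughout, $\tilde O(\cdot)$ hides factors polylogarithmic in $n$.}
Both works rest on the \emph{restoration lemma}~\cite{ABKCM02}, by which a shortest path avoiding $f$ edges consists of $O(f)$ original shortest paths and edges.
This lemma is false already for one failed vertex.

To the best of our knowledge, no comparable oracle has been known for $f\ge3$ \emph{vertex} faults.
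One can get fast queries with size $\tilde O(n^f)$, by applying~\cite{DP09} to every graph obtained by deleting $f-2$ vertices.
One can also get smaller size with polynomial time per query~\cite{WY13,BS19,KS23}; for example, Karczmarz and Sankowski~\cite{KS23} achieve size $\tilde O(n^2)$ and time $\tilde O(n)$ in unweighted graphs.
The other results give up exactness.
Duan, Gu and Ren~\cite{DGR21} return $(1+\epsilon)$-approximate distances with size $O(n^{2+\epsilon})$ and polylogarithmic query time, and the recent oracle of Long~\cite{Long26} has size $\tilde O(n^{1+1/k})$ and stretch $O(k^6)$.

\paragraph{Main Results.}
We show that any constant number of vertex faults can be handled exactly, at almost the cost of a single distance matrix.
Unless stated otherwise, edge weights are positive integers bounded by a fixed polynomial in $n$, and sizes are measured in $O(\log n)$-bit words.

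\begin{theorem}\label{thm:main}
For all constants $f\ge1$ and $\epsilon>0$, every $n$-vertex undirected weighted graph has an exact $f$-VFT distance oracle with size $O(n^{2+\epsilon})$ and query time $O(1)$.
The oracle is constructed deterministically in $n^{O(f)}$ time.
\end{theorem}

The exponent $2$ cannot be lowered, whatever the query time.
Indeed, the fault-free distances determine an unweighted graph, so $\Omega(n^2)$ bits are needed.
Theorem~\ref{thm:main} is a special case of the following tradeoff.

\begin{theorem}\label{thm:tradeoff}
Fix a constant $f\ge1$.
For every integer $1\le k\le\log\log n$, every $n$-vertex undirected weighted graph has an exact $f$-VFT distance oracle with size $\tilde O(n^{2+4f/k})$ and query time $2^{O(k4^k)}$.
The oracle is constructed deterministically in $n^{O(f)}$ time.
\end{theorem}

\noindent
Taking $k=\lceil 5f/\epsilon\rceil$ gives Theorem~\ref{thm:main}.
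Taking $k=\lfloor\frac13\log\log\log n\rfloor$ gives size $n^{2+o(1)}$ and query time $(\log n)^{o(1)}$.

Our starting point is the work of Parter and Petruschka~\cite{PP25} on color fault-tolerant distance preservers.
They classify the faults by a few polynomially spaced distance thresholds.
At each threshold they use a neighborhood cover, made of \emph{kernels} inside larger \emph{clusters}, so that one computation per kernel serves all the fault sets located in it.
We use such levels and covers to share table entries among fault sets.
The entries themselves are the \emph{maximizers} of Duan and Ren~\cite{DR22}, and our query follows their recursion.
The difference is that we bound its depth using the covers, without any restoration lemma.

This calls for a new kind of cover (Lemma~\ref{lem:cover}).
Its construction repeatedly sets aside a small set of hub vertices, in the spirit of the low-degree hierarchy of Duan and Pettie~\cite{DP20} and its distance versions~\cite{DGR21,Long26}.
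The closest of these is Long's hierarchy, which also carries a neighborhood cover at every level.
Those structures support connectivity and approximate distances, so they are free to reroute a path.
For exact distances we must control the shortest path itself, including its vertices that are not hubs.
We do so by absorbing into a kernel the short replacement paths between its hubs.

\paragraph{Other Fault-Tolerant Structures.}
Appendix~\ref{sec:other} contains three further results.
First, Theorem~\ref{thm:main} extends to mixed vertex and edge faults.
For polynomially bounded weights, this reduces the size of the constant-time edge-fault oracle of~\cite{DR22} from $O(n^4)$ to $O(n^{2+\epsilon})$.
Second, it holds for directed acyclic graphs with arbitrary weights.
Third, we get a substitute for the restoration lemma under vertex faults: there is a set of $O(n^{2+\epsilon})$ paths such that every replacement path is a concatenation of $O(1)$ of them.

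\paragraph{Concluding Remarks.}
Our covers rely on the symmetry of distances, and we do not obtain these bounds for general directed graphs.
We also leave open whether the $n^{o(1)}$ overhead in the size can be made polylogarithmic, and whether the bound on the weights can be dropped.
Our construction enumerates all fault sets, as does that of~\cite{DR22}.
Finally, the constant query time in Theorem~\ref{thm:main} is doubly exponential in $f/\epsilon$.

\section{Preliminaries}

The graph $G=(V,E)$ is simple and undirected, with $V=\{1,\dots,n\}$ and integer weights in $[1,W]$, where $W=n^{O(1)}$.
Asymptotic notation may hide a dependence on $f$ and on the exponent in the bound on $W$.
Logarithms are in base $2$, and $n$ is assumed to be large enough.
A \emph{fault set} is a set of at most $f$ vertices.
For a graph $H$, we write $B_H(v,r)=\{u\mid \dist_H(u,v)\le r\}$.
A vertex set has \emph{weak diameter} $d$ in $H$ if any two of its vertices are within distance $d$ in $H$.

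To make shortest paths unique, we add $2^i\eta$ to the weight of the $i$-th edge, where $\eta>0$ is infinitesimal.
The perturbation is only used to compare paths; all lengths and distances refer to the original weights.
For a fault set $F$, we denote by $\pi(u,v\mid F)$ the unique shortest path from $u$ to $v$ in $G-F$, if one exists.
Any path of this form, possibly a single vertex, is a \emph{replacement path}.
We write $P[a,b]$ for the subpath of $P$ from $a$ to $b$.
By uniqueness, if $P=\pi(u,v\mid F)$ then $P[a,b]=\pi(a,b\mid F)$, so subpaths of replacement paths are replacement paths.
To \emph{partition} a path means to split its vertices into disjoint subpaths; the edges between consecutive parts belong to no part.

We use ordinary neighborhood covers as a black box.

\begin{lemma}[\cite{AP90,ABCP98}]\label{lem:AP}
There is a constant $c_0\ge1$ for which the following holds.
Given an undirected weighted graph $H$ with at most $n$ vertices and a number $r>0$, one can deterministically compute in polynomial time a collection of subsets of $V(H)$ such that:
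every ball $B_H(v,r)$ is contained in one of the sets;
every set has weak diameter $c_0r\log n$ in $H$;
and every vertex lies in $O(\log n)$ sets.
\end{lemma}

\section{Oracle for Exact Distances under Vertex Faults}\label{sec:oracle}

This section proves Theorem~\ref{thm:tradeoff}, assuming the cover of Lemma~\ref{lem:cover}, which we construct in Section~\ref{sec:cover}.
We fix the integer $1\le k\le\log\log n$.

\subsection{Framework and Overview}\label{sec:framework}

Let $a\ne b$ be vertices and let $R\subseteq V-\{a,b\}$.
An \emph{$R$-maximizer} for $(a,b)$ is a fault set $D\subseteq R$ that makes $\pi(a,b\mid D)$ as long as possible under the perturbed weights, where a missing path counts as infinitely long.
The next observation is due to Duan and Ren~\cite{DR22}.

\begin{observation}[Maximizer observation]\label{obs:max}
Let $D$ be an $R$-maximizer for $(a,b)$, and let $F\subseteq R$ be a fault set.
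Then $\dist_{G-D}(a,b)\ge\dist_{G-F}(a,b)$.
Moreover, if $\pi(a,b\mid F)$ exists and avoids $D$, then it equals $\pi(a,b\mid D)$.
\end{observation}
\begin{proof}
Since $F$ is one of the candidates for $D$, the path $\pi(a,b\mid D)$ is at least as long as $\pi(a,b\mid F)$.
If the latter path survives in $G-D$, then the reverse inequality holds too, and the paths coincide by uniqueness.
\end{proof}

Thus, a stored maximizer either gives the answer, or gives at most $f$ vertices, one of which lies on the desired path $P$.
We can try each such vertex $y$, and recurse on $(a,y)$ and $(y,b)$.
The difficulty is that $y$ might be just one step away from $a$.
We need to choose the regions $R$ so that the recursion has constant depth, while each pair $(a,b)$ uses only few regions.

\paragraph{A Warm-Up.}
Suppose for a moment that $G$ is a directed acyclic graph.
Split its topological order into nested intervals, each having $n^{1/k}$ children.
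For each $x\in F$, take the smallest interval that contains $x$ and one of $a,b$, and put into $R$ the child of this interval that contains $x$.
For a given pair $(a,b)$ there are only $O(kn^{1/k})$ such children, so all the needed maximizers can be stored.
The vertex $y$ now lies in an interval around a fault, and this interval contains neither $a$ nor $b$.
The path $P$ visits the interval in one contiguous stretch, so after splitting at $y$ the interval cannot play this role again.
Hence the recursion has depth at most $fk$.

In an undirected graph, the natural replacement for the intervals is a sequence of neighborhood covers with growing radii.
But a single failed vertex can shatter a set of small diameter.
For example, let $G$ be a long path together with an apex adjacent to all its vertices.
The whole graph has diameter $2$, and this says nothing about the distances after the apex fails.
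We therefore use the following fault-tolerant covers.

\begin{lemma}\label{lem:cover}
There is a number $\Lambda\ge1$ with $\Lambda=O(\log^2 n)$ for which the following holds.
Given $r\ge1$ and an integer $1\le h\le\lceil\log n\rceil$, one can deterministically compute in $n^{O(f)}$ time a partition of $V$ into \emph{kernels}, and a \emph{cluster} containing each kernel, with the properties below.
Call a path \emph{covered} if it is contained in the cluster of every kernel that it meets.
\begin{itemize}[itemsep=0pt]
\item \emph{(Covering)} Every replacement path of length at most $r$ can be partitioned into fewer than $2^h$ covered subpaths.
\item \emph{(Diameter)} For every kernel $K$ and fault set $F$, the set $K-F$ is a union of $O(n^{1/h})$ sets, each of weak diameter $\Lambda r$ in $G-F$.
\item \emph{(Overlap)} Every vertex lies in the clusters of $O(h\log n)$ kernels.
\end{itemize}
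\end{lemma}

No value of $h$ makes both $2^h$ and $n^{1/h}$ constant.
So at each radius we use two covers, from opposite ends of this tradeoff.

\paragraph{Levels.}
Define distance thresholds $d_j:=n^{j/k}$, and let $J$ be the least integer with $d_J\ge nW$.
Note that $J=O(k)$.
For each \emph{level} $j=1,\dots,J-1$, we apply Lemma~\ref{lem:cover} twice:
\begin{itemize}[itemsep=0pt]
\item The \emph{coarse cover} has $r=\Lambda d_j$ and $h=k$.
\item The \emph{fine cover} has $r=d_j$ and $h=\lceil(\log n)/k\rceil$. Here $2^h\le2n^{1/k}$ and $n^{1/h}\le2^k$.
\end{itemize}
For $v\in V$, let $K_j(v)$ be the coarse kernel containing $v$, and let $X_j(v)$ be its cluster.
The \emph{cell} $C_j(v)$ is the intersection of $K_j(v)$ with the fine kernel containing $v$.
The cells of each level partition $V$.
We add two trivial levels, by setting $C_0(v):=\{v\}$ and $K_J(v):=X_J(v):=V$.

The next lemma recovers the two properties of intervals that the warm-up used.
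Item~(1) says that a kernel has few children, if we count only those visited by the path.
Item~(2) says that the path visits a cell in few stretches, none of which leaves the corresponding cluster.

\begin{lemma}\label{lem:levels}
There are numbers $N=\tilde O(n^{3/k})$ and $z=O(4^k)$ such that the following hold for every replacement path $P=\pi(s,t\mid F)$ and every $x\in V$:
\begin{enumerate}[label=(\arabic*),itemsep=0pt]
\item For $1\le j\le J$, the set $P\cap K_j(x)$ meets at most $N$ cells of level $j-1$.
\item For $1\le j\le J-1$, there are at most $z$ subpaths of $P$, each contained in $X_j(x)$, whose union contains $P\cap C_j(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Recall that $P$ is a shortest path in $G-F$.
Hence, if a set has weak diameter $d$ in $G-F$, then all its vertices on $P$ lie in one subpath of $P$ of length at most $d$.

(1) For $j<J$, apply the diameter property of the coarse cover.
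It shows that $P\cap K_j(x)$ is contained in $O(n^{1/k})$ subpaths of $P$, each of length at most $\Lambda^2d_j$.
The same is true for $j=J$, since $P$ itself has length at most $nW\le d_J$.
Partition each of these subpaths into at most $\Lambda^2n^{1/k}+1$ subpaths of length less than $d_{j-1}$.
This gives $\tilde O(n^{2/k})$ short subpaths in total.
If $j=1$, each of them is a single vertex, and we are done.

Suppose $j\ge2$, and consider a short subpath $Q$ and the two covers of level $j-1$.
A covered path meets only $O(h\log n)$ kernels, because its first vertex lies in the clusters of all of them.
So, by the covering property, $Q$ meets $\tilde O(n^{1/k})$ fine kernels and $O(2^kk\log n)=\tilde O(1)$ coarse kernels.
It therefore meets $\tilde O(n^{1/k})$ cells, and summing over $Q$ proves the claim.

(2) By the diameter property of the fine cover, $P\cap C_j(x)$ is contained in $O(2^k)$ subpaths of $P$, each of length at most $\Lambda d_j$.
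By the covering property of the coarse cover, each of these can be partitioned into fewer than $2^k$ subpaths that are covered in the coarse cover.
Keep only the parts that meet $C_j(x)$.
They meet $K_j(x)$, so they are contained in $X_j(x)$.
\end{proof}

One difference from the warm-up remains.
A kernel may contain very many cells of the level below, so we cannot afford a table entry for each.
But by item~(1), the cell of a fault only has to be told apart from $N$ others.
For this, it is enough to specify its color in a suitable coloring of the cells.
Such hashing is familiar from replacement path coverings~\cite{WY13,KP21}, where it is applied to single vertices or edges.

\subsection{Oracle Description}\label{sec:description}

Queries with $F=\emptyset$ or $s=t$ are answered from the distance matrix of $G$, which we store.
From now on, we only consider queries with $F\ne\emptyset$ and $s\ne t$.

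\paragraph{Step 1: Lists of Kernels.}
We compute the covers of all levels.
For $1\le j\le J$ and $u\in V$, let $L_j(u)$ be the list of the distinct kernels $K_j(x)$ for which $u\in X_j(x)$.
By the overlap property, $|L_j(u)|=O(k\log n)$.
For every $j,u,x$, we store whether $u\in X_j(x)$, and if so, the position of $K_j(x)$ in $L_j(u)$.

\paragraph{Step 2: Coloring the Cells.}
Let $M:=\lceil fJNn^{1/k}\rceil$.
A \emph{coloring} $\chi$ assigns one of $M$ colors to each cell of the levels $0,\dots,J-1$.

\begin{definition}[Good Coloring]\label{def:good}
Let $(s,t,F)$ be a query for which $P=\pi(s,t\mid F)$ exists.
A coloring $\chi$ is \emph{good} for this query if, for all $x\in F$, $1\le j\le J$ and $y\in P\cap K_j(x)$,
\[
\chi(C_{j-1}(y))=\chi(C_{j-1}(x))\quad\Longrightarrow\quad C_{j-1}(y)=C_{j-1}(x).
\]
\end{definition}

\begin{lemma}\label{lem:colorings}
One can deterministically compute in $n^{O(f)}$ time a family $\mathcal H$ of $O(k)$ colorings that contains a good coloring for every query whose path exists.
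\end{lemma}
\begin{proof}
Identify each cell with its smallest vertex, and let $p\in(n,2n]$ be a prime.
Consider the $O(n^2)$ colorings $u\mapsto((\alpha u+\beta)\bmod p)\bmod M$, where $1\le\alpha<p$ and $0\le\beta<p$.
Under a uniformly random one, two distinct cells of the same level get the same color with probability at most $1/M$~\cite{CW79}.
By Lemma~\ref{lem:levels}(1), a given query requires at most $fJN$ pairs of cells to get different colors.
So the random coloring fails to be good for it with probability at most $n^{-1/k}$.

By averaging, for any set of queries, some coloring is good for all but an $n^{-1/k}$ fraction of them.
We find such a coloring by exhaustive search, add it to $\mathcal H$, and repeat with the remaining queries.
There are at most $n^{f+2}$ queries, so none remains after $k(f+2)+1$ rounds.
\end{proof}

We store the color $\chi(C_j(v))$ for every $\chi\in\mathcal H$, level $j<J$ and vertex $v$.

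\paragraph{Step 3: Blocks and Their Maximizers.}
Fix $\chi\in\mathcal H$ and vertices $a\ne b$.
A \emph{block} for $(a,b)$ is a triplet $(j,K,c)$, where $1\le j\le J$, the kernel $K$ appears in $L_j(a)$ or in $L_j(b)$, and $c$ is a color.
The \emph{vertices} of this block are
\[
\{v\in K\mid\chi(C_{j-1}(v))=c\}.
\]
We keep a table entry for every $\chi$, every pair $(a,b)$, and every $f$-tuple of blocks for $(a,b)$.
Let $R$ be the set of vertices of these $f$ blocks, excluding $a$ and $b$.
The entry stores an $R$-maximizer $D$ for $(a,b)$, together with $\dist_{G-D}(a,b)$.

The table is a multidimensional array.
In its index, the kernel of a block is given by one bit, which selects $a$ or $b$, and by a position in the selected list.

\paragraph{Step 4: Answering a Query.}
Let $\ell^*:=fJz$.
Given $(s,t,F)$, we return the minimum of $\Est_\chi(s,t,\ell^*)$ over $\chi\in\mathcal H$, where $\Est_\chi$ is the following recursive procedure.

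\begin{mdframed}[nobreak=true]
\begin{center}\textbf{The Procedure $\Est_\chi(a,b,\ell)$}\end{center}
The arguments are distinct vertices $a,b\in V-F$ and an integer $\ell\ge0$.
\begin{enumerate}[itemsep=2pt]
\item For each $x\in F$, find the least $j\ge1$ such that $X_j(x)$ contains $a$ or $b$.
The \emph{block of $x$} is $\big(j,\,K_j(x),\,\chi(C_{j-1}(x))\big)$.
\item Look up the entry of $\chi$, $(a,b)$ and these blocks, repeating one block if $|F|<f$.
Let $D$ be its maximizer, and let $\delta=\dist_{G-D}(a,b)$.
\item If $\ell=0$, return $\delta$. Otherwise, return
\[
\min\Big\{\delta,\ \min_{y\in D-F}\big(\Est_\chi(a,y,\ell-1)+\Est_\chi(y,b,\ell-1)\big)\Big\}.
\]
\end{enumerate}
\end{mdframed}

The level $j$ in line~1 exists since $X_J(x)=V$.
The recursive calls have legal arguments since $a,b\notin D$.

\subsection{Size and Running Time Analysis}\label{sec:analysis}

The distance matrix and the data of Steps~1 and~2 take $O(kn^2)$ words.
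For each pair $(a,b)$, the number of possible indices of a block is $O(J\cdot k\log n\cdot M)=\tilde O(n^{4/k})$.
Each table entry takes $O(1)$ words.
Hence, the total size is
\[
|\mathcal H|\cdot n^2\cdot\big(\tilde O(n^{4/k})\big)^f=\tilde O(n^{2+4f/k}).
\]
Each entry is computed by trying all fault sets, so the whole construction takes $n^{O(f)}$ time.

A call to $\Est_\chi$ finds its table entry in $O(fJ)=O(k)$ time, and makes at most $2f$ recursive calls.
The recursion has depth $\ell^*=O(k4^k)$.
So the query time is $|\mathcal H|\cdot O(k)\cdot(2f)^{\ell^*+1}=2^{O(k4^k)}$.

\subsection{Correctness}\label{sec:correctness}

Fix a query $(s,t,F)$.
In every call, each $x\in F$ is a vertex of its own block, and is different from $a$ and $b$.
Thus, the entry that is looked up has $F\subseteq R$, and Observation~\ref{obs:max} applies to it.
This already shows that the oracle never underestimates.

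\begin{observation}\label{obs:sound}
For every $\chi\in\mathcal H$, every call satisfies $\Est_\chi(a,b,\ell)\ge\dist_{G-F}(a,b)$.
\end{observation}
\begin{proof}
We have $\delta\ge\dist_{G-F}(a,b)$ by Observation~\ref{obs:max}.
The other terms in line~3 are at least $\dist_{G-F}(a,b)$ by induction on $\ell$ and the triangle inequality in $G-F$.
\end{proof}

In particular, the answer is correct if $s$ and $t$ are disconnected in $G-F$.
So assume that $P=\pi(s,t\mid F)$ exists, and fix a coloring $\chi\in\mathcal H$ that is good for the query.

For each $x\in F$ and $1\le j\le J-1$, fix the at most $z$ nonempty subpaths of $P$ given by Lemma~\ref{lem:levels}(2).
We call all these subpaths \emph{zones}; there are at most $fJz=\ell^*$ of them.
For vertices $a,b$ that appear on $P$ in this order, a zone is \emph{inner for $(a,b)$} if it is contained in $P[a,b]$ and contains neither $a$ nor $b$.
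Let $\Phi(a,b)$ be the number of such zones.
The key point is that every split of $P$ uses up a zone.

\begin{lemma}\label{lem:progress}
Let $a\ne b$ appear on $P$ in this order, and let $D$ be the maximizer looked up by $\Est_\chi(a,b,\cdot)$.
Then every $y\in D\cap P[a,b]$ satisfies
\[
\Phi(a,y)+\Phi(y,b)\le\Phi(a,b)-1 .
\]
\end{lemma}
\begin{proof}
Since $y\in D$, it is a vertex of the block of some $x\in F$.
Let $j$ be the level of this block.
Then $y\in P\cap K_j(x)$, and the cells $C_{j-1}(y)$ and $C_{j-1}(x)$ have the same color.
As $\chi$ is good, we get $y\in C_{j-1}(x)$.
Now $y\ne x$ because $P$ avoids $F$, while $C_0(x)=\{x\}$.
Therefore $j\ge2$.

By Lemma~\ref{lem:levels}(2), the vertex $y$ lies in a zone $Z\subseteq X_{j-1}(x)$.
By the minimality of $j$ in line~1, neither $a$ nor $b$ belongs to $X_{j-1}(x)$.
Thus $Z$ is a subpath of $P$ that meets $P[a,b]$ and avoids $a$ and $b$, which means that it is inner for $(a,b)$.
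Since it contains $y$, it is inner for neither $(a,y)$ nor $(y,b)$.
Finally, a zone that is inner for one of $(a,y)$ and $(y,b)$ is also inner for $(a,b)$, and no zone is inner for both.
\end{proof}

\begin{lemma}\label{lem:exact}
If $a\ne b$ appear on $P$ in this order and $\ell\ge\Phi(a,b)$, then $\Est_\chi(a,b,\ell)=\dist_{G-F}(a,b)$.
\end{lemma}
\begin{proof}
By Observation~\ref{obs:sound}, only the upper bound needs proof.
We use induction on $\Phi(a,b)$.
Recall that $P[a,b]=\pi(a,b\mid F)$.
If this path avoids $D$, then $\delta=\dist_{G-F}(a,b)$ by Observation~\ref{obs:max}, and we are done.

Otherwise, take $y\in D\cap P[a,b]$, and note that $y\notin F$.
By Lemma~\ref{lem:progress}, we have $\ell\ge\Phi(a,b)\ge1$, and both $\Phi(a,y)$ and $\Phi(y,b)$ are at most $\Phi(a,b)-1\le\ell-1$.
So line~3 tries $y$, and by induction the two calls return $\dist_{G-F}(a,y)$ and $\dist_{G-F}(y,b)$.
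Their sum is $\dist_{G-F}(a,b)$, since $y$ lies on $P[a,b]$.
\end{proof}

As $\Phi(s,t)\le\ell^*$, the good coloring yields exactly $\dist_{G-F}(s,t)$, and no other coloring yields less.
Theorem~\ref{thm:tradeoff} follows.

\section{Fault-Tolerant Neighborhood Covers}\label{sec:cover}

It remains to prove Lemma~\ref{lem:cover}.
Fix $r$ and $h$, and set
\[
\rho:=c_0r\log n,\qquad \rho':=2\rho\log(2n),\qquad q:=\lceil2fn^{1/h}\rceil+2,
\]
where $c_0$ is the constant of Lemma~\ref{lem:AP}.

\subsection{Removing the Hubs}

Given a set $U$ of terminals, we find a much smaller set $U'$ of hubs.
After the hubs are deleted, no fault set can scatter a group of nearby terminals into many distant parts.
The size of $U'$ is bounded by a girth argument, like the one for greedy spanners~\cite{ADDJS93}.

\begin{lemma}\label{lem:hubs}
Given a nonempty $U\subseteq V$, one can compute in $n^{O(f)}$ time a set $U'\subseteq V$ with $|U'|<|U|/n^{1/h}$ such that $H:=G-U'$ has the following property.
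For every $x\in V(H)$ and every fault set $F$, the set $(U\cap B_H(x,\rho))-F$ is contained in the union of fewer than $q$ balls of radius $\rho'$ in $H-F$.
\end{lemma}
\begin{proof}
Start with $U'=\emptyset$.
For a vertex $x\notin U'$ and a fault set $D\subseteq V-U'$, perform the following test.
Scan the vertices of $(U\cap B_{G-U'}(x,\rho))-D$ in increasing order.
Keep a vertex if, in $G-U'-D$, its distance from every previously kept vertex exceeds $\rho'$.
If at least $q$ vertices are kept, we make a \emph{step}: we record $q$ of them, add $D$ to $U'$, and start the tests over.
We stop when no test leads to a step.

At that point the stated property holds.
Indeed, in the test for $x$ and $D=F-U'$, fewer than $q$ vertices are kept, and every scanned vertex is within distance $\rho'$ of one of them in $H-F$.

Let $T_1,\dots,T_p\subseteq U$ be the recorded sets, and let $U'_\alpha$ be the set $U'$ after step $\alpha$, with $U'_0=\emptyset$.
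Any two distinct vertices $u,v\in T_\alpha$ satisfy
\begin{equation}\label{eq:step}
\dist_{G-U'_{\alpha-1}}(u,v)\le2\rho
\qquad\text{and}\qquad
\dist_{G-U'_\alpha}(u,v)>\rho'\ge2\rho .
\end{equation}
So every step enlarges $U'$.
Hence $p\le n$, and the running time is $n^{O(f)}$.

If $p=0$ then $U'=\emptyset$, so assume $p\ge1$.
Form the bipartite graph $I$ that joins each step $\alpha$ to the $q$ vertices of $T_\alpha$.
It has $p+|U|\le2n$ nodes and $pq$ edges.
We claim that $pq<2(p+|U|)$.

Suppose otherwise.
Then repeatedly deleting nodes of degree at most $2$ leaves a nonempty subgraph of $I$ with minimum degree at least $3$.
Let $d=\lceil\log(2n)\rceil$.
This subgraph has a cycle of length at most $2d$, as otherwise a BFS of depth $d$ would reach more than $2^d\ge2n$ nodes.
The cycle contains $g\le d$ steps.
Let $\alpha$ be the earliest of them, and let $u,v\in T_\alpha$ be its two neighbors on the cycle.
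The rest of the cycle connects $u$ to $v$ through $g-1$ later steps.
By~\eqref{eq:step}, each later step provides a path of length at most $2\rho$ between its two neighbors on the cycle, and this path avoids $U'_\alpha$.
Therefore
\[
\dist_{G-U'_\alpha}(u,v)\le2\rho(g-1)<2\rho\log(2n)=\rho',
\]
which contradicts~\eqref{eq:step}.
This proves the claim, and we conclude that
\[
|U'|\le fp<\frac{2f|U|}{q-2}\le\frac{|U|}{n^{1/h}}. \qedhere
\]
\end{proof}

\subsection{Kernels and Clusters}

Let $U_0:=V$.
Obtain $U_{i+1}$ by applying Lemma~\ref{lem:hubs} to $U_i$, or set $U_{i+1}:=\emptyset$ if $U_i=\emptyset$.
These sets need not be nested.
By the size bound of the lemma, $U_h=\emptyset$.
For $0\le i\le h-1$, let $G_i:=G-U_{i+1}$, and let $\mathcal N_i$ be the cover of $G_i$ with radius $r$ given by Lemma~\ref{lem:AP}.

Ranking each vertex by the last set $U_i$ that contains it would not give the covering property.
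A short path may alternate many times between hubs and ordinary vertices, and once the hubs are deleted, these ordinary vertices may be far apart.
We therefore raise the rank of every vertex that lies on a short replacement path between hubs.

\begin{definition}[Witness and Rank]
For $0\le i\le h-1$, an \emph{$i$-witness} is a replacement path of $G$ that has length at most $r$, is contained in $G_i$, and has both endpoints in $U_i$.
For $v\in V$, $\rank(v)$ is the largest $i$ such that $v$ lies on an $i$-witness.
\end{definition}

The rank is well defined: if $i$ is the largest index with $v\in U_i$, then the single vertex $v$ is an $i$-witness.
For a vertex $v$ of rank $i$, choose a set $\home(v)\in\mathcal N_i$ that contains $B_{G_i}(v,r)$.
(Choosing such sets is the usual way to turn a cover into a sparse partition~\cite{JLNRS05}.)
Two vertices belong to the same \emph{kernel} if they have the same rank and the same home.
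This common home is the \emph{cluster} of the kernel, and it clearly contains the kernel.
All of this can be computed in $n^{O(f)}$ time, by listing all replacement paths.

\subsection{Proof of the Cover Properties}

\paragraph{Overlap.}
Each set in each $\mathcal N_i$ serves as the cluster of at most one kernel of rank $i$.
A vertex lies in $O(\log n)$ sets of each $\mathcal N_i$, and hence in the clusters of $O(h\log n)$ kernels.

\paragraph{Covering.}
Let $Q$ be a replacement path of length at most $r$.
Its \emph{height} is the largest $i$ such that $Q$ meets $U_i$, which is at most $h-1$.
We show by induction that a path of height $i$ can be partitioned into at most $2^{i+1}-1$ covered subpaths.

Let $Q'$ be the subpath of $Q$ from its first vertex in $U_i$ to its last vertex in $U_i$.
By the maximality of $i$, the path $Q'$ is contained in $G_{i'}$ for every $i\le i'\le h-1$.
In particular, it is an $i$-witness.
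So every $v\in Q'$ has some rank $i'\ge i$, and then
\[
Q'\subseteq B_{G_{i'}}(v,r)\subseteq\home(v).
\]
This says that $Q'$ is covered.
If $i=0$, then $Q'=Q$.
Otherwise, what remains of $Q$ is a prefix and a suffix, each of which is empty or has height less than $i$.
By induction, the total number of parts is at most $1+2(2^i-1)=2^{i+1}-1$.

\paragraph{Diameter.}
Lemma~\ref{lem:hubs} only controls the endpoints of witnesses.
To control their other vertices, we need the following fact.

\begin{observation}\label{obs:disjoint}
Let $a\ne b$ be vertices.
A family of replacement paths between $a$ and $b$ whose interiors are nonempty and pairwise disjoint has at most $f+1$ members.
\end{observation}
\begin{proof}
Suppose it has $f+2$ members.
Let $\pi(a,b\mid D)$ be the longest one under the perturbed weights.
As $|D|\le f$ and $a,b\notin D$, one of the other $f+1$ paths avoids $D$.
That path is shorter than $\pi(a,b\mid D)$, a contradiction.
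\end{proof}

Fix a kernel $K$ of rank $i$ with cluster $X$, and a fault set $F$.
Let $A:=X\cap U_i$.
For each $v\in K-F$, fix an $i$-witness $Q_v$ through $v$.
Since $Q_v\subseteq B_{G_i}(v,r)\subseteq X$, both endpoints of $Q_v$ lie in $A$.
Walk from $v$ along $Q_v$ in both directions.
There are two kinds of vertices $v$.

\begin{itemize}
\item \emph{One of the walks reaches an endpoint without meeting $F$.}
Then $v$ is within distance $r$ of $A-F$ in $G-F$.
The set $X$ has weak diameter $\rho$ in $G_i$, so $A\subseteq U_i\cap B_{G_i}(x,\rho)$ for any $x\in X$.
By Lemma~\ref{lem:hubs}, the set $A-F$ is contained in fewer than $q$ balls of radius $\rho'$ in $G_i-F$, which is a subgraph of $G-F$.
Hence, all vertices of this kind lie in fewer than $q$ balls of radius $\rho'+r$ in $G-F$.

\item \emph{Both walks meet $F$.}
Let $a,b\in F$ be the first faults that they meet, and let $S_v:=Q_v[a,b]$.
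This is a replacement path of length at most $r$, whose interior contains $v$ and avoids $F$.
Fix the pair $\{a,b\}$.
Among the paths $S_v$ with these endpoints, choose a maximal family with pairwise disjoint interiors.
By Observation~\ref{obs:disjoint}, it has at most $f+1$ members; mark one interior vertex in each.
By maximality, every $S_v$ with endpoints $a,b$ shares an interior vertex with some member.
So $v$ reaches a marked vertex by walking inside two interiors, a distance of at most $2r$ in $G-F$.
Hence, all vertices of this kind lie in at most $\binom f2(f+1)$ balls of radius $2r$ in $G-F$.
\end{itemize}

Altogether, $K-F$ is a union of at most $q+\binom f2(f+1)=O(n^{1/h})$ sets, each of weak diameter $2\rho'+4r$ in $G-F$.
This is the diameter property with $\Lambda:=4c_0\log n\log(2n)+4$, and the proof of Lemma~\ref{lem:cover} is complete.

\appendix

\section{Other Types of Fault-Tolerant Structures}\label{sec:other}

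Throughout this appendix, $f\ge1$ and $0<\epsilon\le1$ are constants.

\subsection{Mixed Vertex and Edge Faults}

Subdividing the edges turns edge faults into vertex faults, but may create $\Omega(n^2)$ vertices.
The following reduction is more economical.

\begin{theorem}
Every $n$-vertex undirected weighted graph has an oracle of size $O(n^{2+\epsilon})$ that returns $\dist_{G-F}(s,t)$ in $O(1)$ time, for any $F\subseteq V\cup E$ with $|F|\le f$ and any $s,t\in V-F$.
\end{theorem}
\begin{proof}
Let $\kappa=\lceil4/\epsilon\rceil$ and $\Delta=nW$.
Name the vertices by distinct strings of $\kappa$ digits in base $\lceil n^{1/\kappa}\rceil$, and write $u[i]$ for the $i$-th digit of $u$.
Construct $G'$ from $G$ by adding a \emph{port} $a_{i,d}$ for every vertex $a$, position $i$ and digit $d$.
Join this port to each neighbor $u$ of $a$ in $G$ that has $u[i]\ne d$, by an edge whose weight is $\Delta$ plus the weight of $(a,u)$.
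The graph $G'$ has $O(n^{1+1/\kappa})$ vertices.
We store the edge weights of $G$ in a matrix, and the oracle of Theorem~\ref{thm:main} for $G'$ with parameters $2f+1$ and $\epsilon/4$.
The total size is $O(n^{2+\epsilon})$.

Given a query, let $Y$ consist of $s$, $t$, the failed vertices, and the endpoints of the failed edges.
Then $|Y|\le2f+2$.
Call a path in $G$ a \emph{link} if its endpoints are in $Y-F$, it has at least two edges, and its interior avoids $Y$.
A link contains no failed vertex or edge.
Conversely, any $s$--$t$ path in $G-F$ is a concatenation of links and of surviving edges between vertices of $Y-F$.
So it suffices to find the length of a shortest link between every two distinct $a,b\in Y-F$, and then to solve a shortest path problem on $O(1)$ vertices.

For each $i$, query the distance from $a_{i,b[i]}$ to $b$ in $G'-(Y-\{b\})$.
A path that visits a second port has length at least $3\Delta$.
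A path that does not visit a second port becomes a link when its first vertex is replaced by $a$, and its length is $\Delta$ plus the length of this link, which is less than $2\Delta$.
Every link from $a$ to $b$ arises in this way for some $i$, since its second vertex differs from $b$ in some digit.
Thus, if the smallest of the $\kappa$ answers is below $2\Delta$, then subtracting $\Delta$ gives the desired length.
Otherwise, there is no link.
\end{proof}

\subsection{Directed Acyclic Graphs}

\begin{theorem}
Every $n$-vertex directed acyclic graph with arbitrary edge weights has an exact $f$-VFT distance oracle with size $O(n^{2+\epsilon})$ and query time $O(1)$, provided that a path length fits in $O(1)$ words.
\end{theorem}
\begin{proof}
Let $k=\lceil5f/\epsilon\rceil$, $B=\lceil n^{1/k}\rceil$ and $J=k$.
For $0\le j\le J$, cut a topological order into consecutive intervals of $B^j$ vertices, where the last one may be shorter.
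Let $K_j(v)=X_j(v)=C_j(v)$ be the interval containing $v$.
Every vertex lies in one cluster per level.
Lemma~\ref{lem:levels} holds with $N=B$ and $z=1$, because a directed path meets an interval in a contiguous subpath.
Sections~\ref{sec:description}--\ref{sec:correctness} use nothing else about the levels, and nothing about the graph beyond unique shortest paths and the triangle inequality.
\end{proof}

\subsection{Restoration under Vertex Faults}

In the unweighted path with an apex from Section~\ref{sec:framework}, the failure of the apex creates a replacement path that cannot be written as a concatenation of $o(n)$ original shortest paths.
A slightly larger set of base paths repairs this.

\begin{theorem}
Every $n$-vertex undirected weighted graph has a set $\mathcal B$ of $O(n^{2+\epsilon})$ paths such that every replacement path for at most $f$ vertex faults is a concatenation of $O(1)$ paths from $\mathcal B$.
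\end{theorem}
\begin{proof}
Take the oracle of Theorem~\ref{thm:main}.
Let $\mathcal B$ consist of all the paths $\pi(a,b\mid\emptyset)$, the single-vertex paths, and the path $\pi(a,b\mid D)$ of every table entry for which this path exists.
Consider a query with $F\ne\emptyset$, $s\ne t$ and path $P$, and use the notation of Section~\ref{sec:correctness}.
We claim that $P[a,b]$ is a concatenation of at most $\Phi(a,b)+1$ paths from $\mathcal B$.
If it avoids the maximizer $D$, then it belongs to $\mathcal B$ by Observation~\ref{obs:max}.
Otherwise, split it at some $y\in D\cap P[a,b]$.
By induction and Lemma~\ref{lem:progress}, this gives at most $\Phi(a,y)+\Phi(y,b)+2\le\Phi(a,b)+1$ paths.
In particular, $P$ needs at most $\ell^*+1=O(1)$ paths.
\end{proof}

\end{document}
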